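# The exact threshold for pathwise uniqueness of Brownian SDEs, with time-independent and generic counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hess-Childs and Rowan showed that, for each $\rho>0$, pathwise uniqueness for $dX=b\,dt+dW$ can fail for a time-dependent drift in $L^\infty_tC^{-\rho}_x$. We find the exact threshold. Let $d\ge2$ and let $(a_k)$ be nondecreasing and doubling. Pathwise uniqueness holds for all drifts whose Littlewood–Paley blocks satisfy $\|\Delta_kb\|_\infty\lesssim a_k$ if and only if $\sum_k 1/(ka_k^2)=\infty$. The counterexamples are explicit, time-independent and divergence-free. They belong to every $C^{-\rho}$ and have no strong solution from any starting point. We also prove that strong existence fails almost surely in the self-similar random flows of Armstrong, Bou-Rabee and Kuusi, which answers a question of Hess-Childs and Rowan.

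## 1. Introduction

Let $W$ be a standard Brownian motion in $\mathbb R^d$, and consider
$$dX_t=b(t,X_t)\,dt+dW_t,\qquad X_0=x.\tag{1.1}$$
Write $\Delta_k$, $k\ge0$, for the inhomogeneous Littlewood–Paley blocks, and $C^s=B^s_{\infty,\infty}$.

### Known results

For bounded measurable $b$, equation (1.1) has a unique strong solution [Zv, Ve], and uniqueness even holds path by path [Da]. Krylov and Röckner [KR] extended strong well-posedness to $L^q_tL^p_x$ with $2/q+d/p<1$. For $b\in L^\infty_tC^{-\rho}_x$, the equation is weakly well posed if $\rho<1/2$ [FIR], and also if $\rho<1$ and $\operatorname{div}b=0$ [GP, HZ].

Hess-Childs and Rowan [HR, Theorem 1.3] constructed, for each $\rho\in(0,1/2)$, a planar drift in $L^\infty_tC^{-\rho}_x\cap L^1_tC^0_x$ with weak uniqueness but without pathwise uniqueness. Luo and Zhao [LZ] later found a drift $t^{-1/2}B(x/\sqrt t)\in L^\infty_tL^d_x$ with no strong solution from the origin.

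Both drifts depend on time and are smooth for $t>0$, so both equations are strongly well posed from any positive time. These results do not locate the threshold between $L^\infty$ and the spaces $C^{-\rho}$, and they do not cover time-independent drifts. The case of the generic random fields of [ABK] is posed as an open problem in [HR, §1.4].

### New results

For distributional drifts, "solution" means the virtual solution of [FIR], recalled in Section 2. For all drifts below, the law of $(X,W)$ is unique, and it is the limit of the laws obtained by mollifying $b$.

Let $X,X'$ be solutions from $x$, driven by the same $W$ and conditionally independent given $W$. Let $U\ni x$ be open, and let $\tau_U$ be the exit time of $X$ from $U$. We say that (1.1) **splits at $x$ in $U$** if
$$\mathbb P\big(X_t\ne X'_t\text{ for all }0<t<\tau_U\big)=1.$$
We omit $U$ when $U=\mathbb R^d$. Splitting rules out pathwise uniqueness on every interval $[0,\varepsilon]$. By uniqueness in law, it also rules out strong solutions on every such interval.

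A **weight** is a nondecreasing sequence $a=(a_k)_{k\ge0}$ with $a_0\ge1$ and $\sup_k a_{2k}/a_k<\infty$. Put
$$\|b\|_{\mathcal B^a}=\sup_k a_k^{-1}\|\Delta_kb\|_\infty .$$
Weights grow at most polynomially, so $L^\infty\subset B^0_{\infty,\infty}\subset\mathcal B^a\subset\bigcap_{\rho>0}C^{-\rho}$.

**Theorem A (exact threshold).** *Let $a$ be a weight.*

1. *If $\sum_{k\ge1}1/(ka_k^2)=\infty$, then for every $d\ge1$, every $b\in L^\infty(\mathbb R_+;\mathcal B^a)$ and every $x$, equation (1.1) has a pathwise unique strong solution.*
2. *If $\sum_{k\ge1}1/(ka_k^2)<\infty$ and $d\ge2$, there is a time-independent, periodic, divergence-free $b\in\mathcal B^a$ for which (1.1) splits at every $x$.*

Thus pathwise uniqueness holds in $B^0_{\infty,\infty}$, and even for $a_k\asymp(\log k)^{1/2}$. It fails for $a_k\asymp(\log k)^{1/2+\varepsilon}$. A planar counterexample is
$$b(x)=\sum_{k\ge1}\log(k+3)\sum_{\xi\in\{(1,0),(0,1),(1,1),(1,-1)\}}\frac{\xi^\perp}{|\xi|}\sin(2^k\xi\cdot x).$$

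Next fix $d\ge2$, $\gamma\in(0,1)$ and $L>1$. Let $K_0,K_1,\dots$ be i.i.d. $C^1$ random fields with values in the antisymmetric matrices. Assume that:

- $K_0$ is centered and stationary, with a finite range of dependence;
- $K_0(0)$ and $\nabla K_0(0)$ have moments of all orders;
- $\mathbb E|e\cdot\operatorname{div}K_0(0)|^2>0$ for every $e\ne0$.

Let $K_*$ be any locally Lipschitz antisymmetric field, possibly random, and set
$$K^\circ=\sum_{k\ge0}L^{-\gamma k}K_k(L^k\,\cdot),\qquad K=K^\circ+K_*.$$
For each integer $R\ge1$, fix $\zeta_R\in C_c^\infty$ equal to $1$ on $B_{R+3}$.

**Theorem B (generic fields).** *For almost every realization of $K$, for every $R$ and every $x\in B_R$, equation (1.1) with $b=\operatorname{div}(\zeta_RK)$ is weakly well posed and splits at $x$ in $B_R$.*

The cutoff only removes growth at infinity. It does not affect the law before exit from $B_R$, because it does not change the mollified drifts there.

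The fields satisfying (J1)–(J4) of [ABK] have this form, with $L=3$ and with $K_*$ collecting the large scales. A time change reduces any positive diffusivity to ours. We need neither the symmetry assumption of [ABK] nor smallness of $\gamma$.

The method also applies when (1.1) is an ordinary integral equation.

**Theorem C (classical solutions).** *Let $d\ge2$ and $1\le q<2$. There is a deterministic, spatially periodic, divergence-free drift*
$$b\in L^q(\mathbb R_+;C_b)\cap\bigcap_{\rho>0}L^\infty(\mathbb R_+;C^{-\rho})$$
*such that, for every $x$, equation (1.1) has an ordinary weak solution, unique in law, and splits at $x$.*

The constructions work with any positive amplitude, so any one of these norms can be made as small as we wish. Hence Theorem C contains [HR, Theorem 1.3]. It uses one drift for all $\rho$, and one coupling that separates at all positive times. We do not treat the fractional noises also studied in [HR].

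### Method and credit

After the Zvonkin transform, the difference of two solutions at distance $2^{-n}$ has relative volatility of order $(\sum_{k\le n}a_k^2)^{1/2}$, once the position is averaged out. Crossing one dyadic scale therefore takes time at least of order $1/(na_n^2)$. For suitable incompressible drifts, the logarithm of the distance grows at exactly this rate.

The averaged motion resembles the two-point motion of the Kraichnan model, studied by Le Jan and Raimond [LR]. Deducing nonuniqueness from uniform separation follows [HR]. Positive Lyapunov exponents are used in a different way in [LZ]. Lemma 2.1(d) is a paracontrolled expansion in the sense of [GIP], and the logarithmic functional in Section 3 comes from [CDL, CJ].

## 2. Solutions and the Zvonkin transform

Write $P_t=e^{t\Delta/2}$, $\delta_zf(x)=f(x+z)-f(x)$, $(\nabla u)_{ij}=\partial_ju^i$ and $A:B=\operatorname{tr}(AB^T)$.

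We use Bernstein's inequality and Bony's estimates for the paraproduct $\prec$ and the resonant product $\circ$. We also use $\|P_tf\|_\infty\lesssim e^{-ct4^k}\|f\|_\infty$ when $f$ has spectrum in an annulus of size $2^k$. See [BCD, Chapter 2].

Let $\beta\in(0,1)\setminus\{1/2\}$ and $b\in L^\infty(\mathbb R_+;C^{\beta-1})$. If $\beta<1/2$, assume $\operatorname{div}b=0$. Put $\beta'=1/2$ if $\beta>1/2$, and $\beta'=\beta/2$ otherwise. For divergence-free $b$, the resonant part of $b\cdot\nabla v$ is $\operatorname{div}(b\circ v)$. In both cases Bony's estimates give
$$\begin{aligned}\|b\cdot\nabla v\|_{C^{\beta-1}}&\lesssim\|b\|_{C^{\beta-1}}\|v\|_{C^{1+\beta'}},\\ \|b\cdot\nabla v-\nabla v\prec b\|_{C^{2\beta-1}}&\lesssim\|b\|_{C^{\beta-1}}\|v\|_{C^{1+\beta}}.\end{aligned}\tag{2.1}$$
If $\operatorname{div}b=0$, the first bound holds with $\|v\|_{C^1_b}=\|v\|_\infty+\|\nabla v\|_\infty$ in place of $\|v\|_{C^{1+\beta'}}$.

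For $\lambda\ge1$, consider
$$u(t)=\int_0^\infty e^{-\lambda s}P_s\big[(b+b\cdot\nabla u)(t+s)\big]\,ds.\tag{2.2}$$
The integral operator maps $L^\infty C^{\beta-1}$ boundedly to $L^\infty C^{1+\beta}$. Its norm as a map to $L^\infty C^{1+\beta'}$ is $O(\lambda^{-(\beta-\beta')/2})$. So for large $\lambda$, contraction gives a unique solution $u\in L^\infty C^{1+\beta}$, and $\|\nabla u\|_\infty\to0$ as $\lambda\to\infty$. All bounds depend on $b$ only through its norm. If $b$ is time-independent, so is $u$.

The function $u$ solves $\partial_tu+\frac12\Delta u+b\cdot\nabla u+b=\lambda u$, so $\partial_tu\in L^\infty C^{\beta-1}$. By interpolation, $u$ is $\frac{1+\beta}2$-Hölder in time and $\nabla u$ is $\frac\beta2$-Hölder in time.

Take $\lambda$ with $\|\nabla u\|_\infty\le1/2$, and set
$$\Phi(t,x)=x+u(t,x),\qquad J=I+\nabla u,\qquad \sigma=J\circ\Phi^{-1},$$
where the inverse is taken in space. A **solution** of (1.1) is a continuous adapted process $X$, on a filtered space carrying an $(\mathcal F_t)$-Brownian motion $W$, such that $Y_t=\Phi(t,X_t)$ satisfies
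$$dY_t=\lambda u(t,X_t)\,dt+\sigma(t,Y_t)\,dW_t.\tag{2.3}$$
For spatially smooth $b$, this is equivalent to (1.1) by Itô's formula.

As an equation for $Y$, (2.3) has bounded continuous coefficients and is uniformly elliptic. By Stroock–Varadhan theory [SV], it has a weak solution that is unique in law and Markov with respect to $(\mathcal F_t)$. Since $W$ can be recovered from $Y$, the joint law $\mathbb X_x$ of $(X,W)$ is unique. Tightness and uniqueness show that $\mathbb X_x$ is weakly continuous in $x$.

Spatial mollifications of $b$ converge in $L^\infty C^{\tilde\beta-1}$ for every $\tilde\beta<\beta$. By (2.1) and (2.2), the corresponding $u$ and $\nabla u$ converge uniformly. Hence $\mathbb X_x$ is the limit of the laws for the mollified equations. In particular, the definition does not depend on $\lambda$.

A **pair** is two solutions $X,X'$ with the same filtration and the same $W$. Conditionally independent copies form a pair, by the Yamada–Watanabe construction [KS, §5.3.D]. For a pair, put $Z=Y'-Y$. Then $\frac12|X'-X|\le|Z|\le\frac32|X'-X|$, and
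$$dZ_t=O(|Z_t|)\,dt+\Sigma_t\,dW_t,\qquad \Sigma_t=J(t,X'_t)-J(t,X_t)=\delta_{Z_t}\sigma(t,Y_t).\tag{2.4}$$

**Lemma 2.1.** *Write $Jb=b+b\cdot\nabla u$, and let $0<h\le1$.*

**(a)** *If a kernel $\kappa$ has spectrum in the support of $\Delta_k$, $k\ge1$, and $\int|\kappa(y)|(1+2^k|y|)\,dy\le1$, then*
$$\|\kappa*(Jb)-J\,(\kappa*b)\|_\infty\lesssim2^{k(1-2\beta)}.$$

**(b)** $\mathbb E|X_{t+h}-X_t-(W_{t+h}-W_t)|\lesssim h^{(1+\beta)/2}$.

*Suppose also that $b$ is time-independent and divergence-free. Put*
$$G=\int_0^1\nabla P_tb\,dt,\qquad\theta=\min(1,2\beta).$$

**(c)** *For bounded Borel $f$,* $\ |\mathbb E[f(X_{t+h})\mid\mathcal F_t]-P_hf(X_t)|\lesssim h^{\beta/2}\|f\|_\infty$.

**(d)** $|\delta_zJ(x)-J(x)\,\delta_zG(x)|\lesssim|z|^\theta$ *for all $x,z$.*

*Proof.* (a) By (2.1), we may replace $b\cdot\nabla u$ by $\nabla u\prec b$. The remaining difference at $x$ is
$$\sum_{|j-k|\le C}\int\kappa(x-y)\big(\Delta_{\le j-2}\nabla u(y)-\nabla u(x)\big)\Delta_jb(y)\,dy.$$
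The bracket is $O(2^{-j\beta}+|x-y|^\beta)$, and $\|\Delta_jb\|_\infty\lesssim2^{j(1-\beta)}$.

(b) Equation (2.3) gives $\mathbb E|X_s-X_t|^2\lesssim|s-t|$ for $|s-t|\le1$. Taylor expansion of $\Phi$ gives $Y_{t+h}-Y_t=J(t,X_t)(X_{t+h}-X_t)$, up to an $L^1$ error $O(h^{(1+\beta)/2})$. Freezing the coefficient in (2.3) gives $Y_{t+h}-Y_t=J(t,X_t)(W_{t+h}-W_t)$, with an error of the same order. Multiply by $J(t,X_t)^{-1}$.

(c) First take mollified $b$ and $f\in C_b^\infty$. Then $v(t,x)=\mathbb E_xf(X_t)$ satisfies
$$v(t)=P_tf+\int_0^tP_{t-s}(b\cdot\nabla v(s))\,ds.$$
For $t\le1$, the divergence-free form of (2.1) gives
$$\|v(t)\|_{C_b^1}\lesssim t^{-1/2}\|f\|_\infty+\int_0^t(t-s)^{\beta/2-1}\|v(s)\|_{C_b^1}\,ds.$$
The singular Gronwall inequality yields $\|v(t)\|_{C_b^1}\lesssim t^{-1/2}\|f\|_\infty$. Therefore
$$\|v(h)-P_hf\|_\infty\lesssim\|f\|_\infty\int_0^h(h-s)^{(\beta-1)/2}s^{-1/2}\,ds\lesssim h^{\beta/2}\|f\|_\infty.$$
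Removing the mollification gives a bound in total variation. Now apply the Markov property.

(d) We may assume $|z|\le1$. Let $R_\lambda=(\lambda-\frac12\Delta)^{-1}$ and $G^\lambda=\nabla R_\lambda b$, so that $\nabla u=\nabla R_\lambda(Jb)$. The difference
$$G-G^\lambda=\int_0^1(1-e^{-\lambda t})\nabla P_tb\,dt-\int_1^\infty e^{-\lambda t}\nabla P_tb\,dt$$
is Lipschitz, because $\|\nabla^2P_tb\|_\infty\lesssim1+t^{(\beta-3)/2}$. So it suffices to treat $G^\lambda$.

Fix $x$ and put $E_k(y)=\Delta_k\nabla u(y)-J(x)\Delta_kG^\lambda(y)$. Apply (a) to the kernels of $2^{k(1-i)}\nabla^{i+1}\Delta_kR_\lambda$, and use $J,G^\lambda\in C^\beta$. This gives
$$|\nabla^iE_k(y)|\lesssim2^{ki}\big(2^{-2k\beta}+|y-x|^\beta2^{-k\beta}\big),\qquad i=0,1.$$
For $k=0$ this bound is trivial. Hence
$$\sum_k|\delta_zE_k(x)|\lesssim\sum_{2^{-k}\ge|z|}|z|2^{k(1-2\beta)}+\sum_{2^{-k}<|z|}|z|^\beta2^{-k\beta}\lesssim|z|^\theta.\qquad\square$$

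## 3. Uniqueness: proof of Theorem A(1)

Take $\beta=3/4$. Fix $T$ and a pair with $X_0=X_0'$.

Lemma 2.1(a) gives $\|\Delta_k(Jb)\|_\infty\lesssim a_k$. By (2.2), $\|\Delta_ku\|_\infty\lesssim4^{-k}a_k$. Put $H_k=\Delta_k\nabla^2u$, so that $\|H_k\|_\infty\lesssim a_k$. Put $X^\vartheta=(1-\vartheta)X+\vartheta X'$. For every $N\ge1$,
$$|\Sigma_t|^2\lesssim|Z_t|^2\int_0^1|H_{\le N}(t,X^\vartheta_t)|^2\,d\vartheta+4^{-N}a_N^2.\tag{3.1}$$

We claim that for stopping times $\tau'\le\tau\le T$, uniformly in $N$ and $\vartheta$,
$$\mathbb E\int_{\tau'}^\tau|H_{\le N}(t,X^\vartheta_t)|^2\,dt\le CNa_N^2\,\mathbb E[\tau-\tau']+C.\tag{3.2}$$
To see this, write
$$|H_{\le N}|^2=\sum_{\substack{j,k\le N\\|j-k|\le1}}H_j\cdot H_k+\sum_{k=2}^NF_k,\qquad F_k=2H_{\le k-2}\cdot H_k.$$
The first sum is $O(Na_N^2)$ pointwise. Each $F_k$ has spectrum in an annulus of size $2^k$, and $\|F_k\|_\infty\lesssim ka_k^2$.

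Set $h=2^{-3k/2}$. We estimate $\mathbb E\int_{\tau'}^\tau F_k(t,X_t^\vartheta)\,dt$ in three steps.

1. Replace the integrand by $F_k(t+h,X^\vartheta_{t+h})$. This costs at most $2h\|F_k\|_\infty$.
2. Replace $X^\vartheta_{t+h}$ by $X_t^\vartheta+W_{t+h}-W_t$. By Lemma 2.1(b) and Bernstein's inequality, this costs $C2^kh^{7/8}\|F_k\|_\infty=C2^{-5k/16}\|F_k\|_\infty$.
3. Condition on $\mathcal F_t$, which contains $\{\tau'\le t<\tau\}$. What remains is at most $T\|P_hF_k\|_\infty\lesssim e^{-c2^{k/2}}\|F_k\|_\infty$.

All three bounds are summable in $k$. This proves (3.2).

Let $f_N(z)=\frac12\log_2(1+4^N|z|^2)$. Then $|\nabla^if_N|\lesssim(|z|+2^{-N})^{-i}$ for $i=1,2$. Itô's formula, (2.4), (3.1) and (3.2) give
$$\mathbb E[f_N(Z_\tau)-f_N(Z_{\tau'})]\le CNa_N^2\,\mathbb E[\tau-\tau']+C.\tag{3.3}$$

Let $\tau_N=T\wedge\inf\{t:|Z_t|\ge2^{-N}\}$. Suppose that $Z$ is not almost surely zero on $[0,T]$. Then $\mathbb P(\tau_N<T)\ge p>0$ for all large $N$. Apply (3.3) to $f_{2N}$ between $\tau_{2N}$ and $\tau_N$:
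$$pN-\tfrac12\le CNa_N^2\,\mathbb E[\tau_N-\tau_{2N}]+C.$$
Thus $\mathbb E[\tau_N-\tau_{2N}]\ge cp\,a_N^{-2}$ for large $N$. Summing over $N=2^j$ gives
$$T\ge cp\sum_{j\ge j_0}a_{2^j}^{-2}.$$
By Cauchy condensation, the right side is infinite. This contradiction proves pathwise uniqueness. The Yamada–Watanabe theorem, applied to (2.3), gives strong existence. $\square$

## 4. A criterion for splitting

Put $r_n=2^{-n}$ and $A_n=\{r_n/4\le|z|\le4r_n\}$. Fix the following **data**:

- an exponent $\beta\in(0,1)\setminus\{1/2\}$, with $\theta=\min(1,2\beta)$, and constants $C_0,n_0$;
- a function $V(z)=\log_2|z|+\phi(z)$, where $\phi\in C^{2,\beta}_{\rm loc}(\mathbb R^d\setminus\{0\})$ and $\phi(Lz)=\phi(z)$ for some $L>1$;
- sequences with $1\le s_n\le m_n$, $\ s_n\le s_{n+1}\le C_0s_n$ and $h_n\ge r_n^2$.

With $\mu_n=h_nm_n^2$, we require
$$\sum_ns_n^{-2}<\infty,\qquad r_n^{\theta-1}=o(s_n),\qquad\mu_n=O(n^{-4}),\qquad\mu_n^\kappa m_n=o(s_n)\ \text{ for all }\kappa>0.\tag{4.1}$$

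Let $b$ be time-independent and divergence-free, with $\|b\|_{C^{\beta-1}}\le C_0$. With $G$ as in Lemma 2.1, define
$$Q_n(x,z)=P_{h_n}\big[\delta_zG\,(\delta_zG)^T\big](x).$$
Call $b$ **stretching at scale $n$** in an open set $U$ if
$$\|\delta_zG\|_\infty\le m_nr_n(|z|/r_n)^\beta\qquad(|z|\le r_n),\tag{S1}$$
$$\operatorname{tr}Q_n(x,z)\le C_0s_n^2r_n^2,\qquad Q_n(x,z):\nabla^2V(z)\ge s_n^2/C_0\qquad(x\in U,\ z\in A_n).\tag{S2}$$
So $m_n$ bounds the difference quotients of $G$ at scale $r_n$, and $s_n$ is their size in mean square.

In this section, constants and $o(\cdot)$ terms depend only on $d$, the data and a time horizon $T$. They do not depend on $b$, on the pair, or on the integer $M$ below.

By dilation invariance of $\phi$, for $|B-I|\le1/2$ we have
$$|B^T\nabla^2V(Bw)B-\nabla^2V(w)|\lesssim|B-I|^\beta|w|^{-2}.$$
We can therefore fix $\lambda$ so large that, in operator norm,
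$$|J(x)^T\nabla^2V(J(x)w)J(x)-\nabla^2V(w)|\le\frac1{2C_0^2r_n^2}\qquad\text{for all }x,\ n\text{ and }w\in A_n.\tag{4.2}$$

Take a smooth partition of unity $\chi_n(z)=\chi(2^nz)$, $n\in\mathbb Z$, on $\mathbb R^d\setminus\{0\}$, with $\chi\ge0$ supported in $\{1/2\le|z|\le2\}$. For a pair, put
$$\ell_t=\log_2^+(1/|Z_t|)\in[0,\infty].$$

**Proposition 4.1.** *Suppose $b$ is stretching in $U$ at the scales $n_0\le n\le3M$. For every pair, with possibly random initial values, and every stopping time $\tau\le T\wedge\tau_U$,*
$$\mathbb E[\ell_\tau\wedge M]+c\sum_{n=1}^Ms_n^2I_n\le\mathbb E[\ell_0\wedge M]+C,\qquad I_n:=\mathbb E\int_0^\tau\chi_n(Z_t)\,dt.\tag{4.3}$$

*Proof.* **Step 1: Itô's formula.** Let $\psi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
$$g(v)=\int_{-\infty}^v\psi(v')\frac{8^{M+v'}}{1+8^{M+v'}}\,dv',\qquad f=g\circ V,\qquad f(0)=0.$$
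Near the origin, $|\nabla^if|\lesssim8^M|z|^{3-i}$ for $i\le2$, so $f\in C_b^2$. Uniformly in $M$,
$$f(Z_t)=M-\ell_t\wedge M+O(1),\qquad|z||\nabla f(z)|\lesssim1.$$
The term of Itô's formula containing $g''$ is nonnegative where $V\le0$, and is uniformly bounded elsewhere. Hence
$$\mathbb E[f(Z_\tau)-f(Z_0)]\ge\sum_{n\in\mathbb Z}\mathbb E\int_0^\tau q_n(Y_t,Z_t)\,dt-C,\tag{4.4}$$
where
$$q_n(y,z)=\tfrac12\chi_n(z)\,g'(V(z))\,\nabla^2V(z):\delta_z\sigma(y)\,\delta_z\sigma(y)^T.$$

Let $n_1\ge n_0$ be a large constant, chosen below. The terms with $n<n_1$ contribute $O(4^{n_1})$. The terms with $n>3M$ contribute at most $C\sum_{n>3M}8^{M-n}4^n\le C$ in absolute value.

Now fix $n_1\le n\le3M$. Write $r=r_n$, $h=h_n$ and $\omega_n=\min(1,8^{M-n})$. On $A_n$ we have $g'(V)\asymp\omega_n$ and $|g''(V)|\lesssim\omega_n$. By (S1), Lemma 2.1(d) and (4.1),
$$|\sigma(y)-\sigma(y')|\lesssim m_nr\,(|y-y'|/r)^\beta\qquad(|y-y'|\le8r).\tag{4.5}$$
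Consequently, for $z,z'\in A_n$,
$$\|q_n\|_\infty\lesssim\omega_nm_n^2,\qquad|q_n(y,z)-q_n(y,z')|\lesssim\omega_nm_n^2(|z-z'|/r)^\beta.\tag{4.6}$$
Note also that $h\le\mu_n$ and $s_n^2\le m_n^2=\mu_n/h\lesssim4^n$.

**Step 2: the Gaussian average.** We show that, if $n_1$ is large,
$$P_h[q_n(\Phi(\cdot),z)](x_0)\ge c\,\omega_ns_n^2\chi_n(z)\qquad(x_0\in U).\tag{4.7}$$
Let $z\in\operatorname{supp}\chi_n$, $J_0=J(x_0)$ and $w=J_0^{-1}z\in A_n$. For $x\in\mathbb R^d$, put
$$w_x=\Phi^{-1}(\Phi(x)+z)-x,\qquad\varrho_x=\min(1,|x-x_0|+r).$$
Then $|w_x|\le4r$. Since $J\in C^\beta$, we have $z=J_0w_x+O(r\varrho_x^\beta)$, so $|w_x-w|\lesssim r\varrho_x^\beta$. Lemma 2.1(d) and (S1) give
$$\delta_z\sigma(\Phi(x))=\delta_{w_x}J(x)=J_0\,\delta_wG(x)+O\big(r^\theta+m_nr\varrho_x^{\beta^2}\big).$$

Take $L^2$ norms in $x$ under the Gaussian law $N(x_0,hI)$. Because $r^2\le h$, the error has norm $O(r^\theta+m_nrh^{\beta^2/2})$, which is $o(s_nr)$ by (4.1). The main term has norm $O(s_nr)$ by (S2). So the left side of (4.7) equals
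$$\tfrac12\chi_n(z)g'(V(z))\Big(Q_n(x_0,w):J_0^T\nabla^2V(J_0w)J_0+o(s_n^2)\Big).$$
By (S2) and (4.2), the bracket is at least $s_n^2/(2C_0)-o(s_n^2)$. This proves (4.7).

**Step 3: the separation moves slowly.** Put $\eta=\mu_n^{1/4}$, which is at most $1/4$ if $n_1$ is large. Let
$$\mathcal E_t=\big\{\min(|Z_t|,|Z_{t+h}|)\le2r,\ |Z_{t+h}-Z_t|>\eta r\big\}.$$
Consider $\tilde Z_s=\int_t^s\mathbf 1_{\{|Z|\le4r\}}\,dZ$ for $s\in[t,t+h]$. On any interval where $|Z|\le4r$, the processes $Z$ and $\tilde Z$ have the same increments. If $\sup|\tilde Z|\le\eta r/2$, then $|Z|$ cannot cross between $2r$ and $4r$ in either direction, so $\mathcal E_t$ does not occur.

The drift part of $\tilde Z$ is at most $Chr\le\eta r/4$. By (4.5), its quadratic variation is at most $C\mu_nr^2$. The exponential martingale inequality gives
$$\mathbb P(\mathcal E_t)\lesssim\exp(-c\mu_n^{-1/2})\lesssim e^{-c'n^2}.\tag{4.8}$$

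**Step 4: averaging.** We make three replacements in $\mathbb E\int_0^\tau q_n(Y_t,Z_t)\,dt$.

1. Replace the integrand by $q_n(Y_{t+h},Z_{t+h})$. This costs at most $2h\|q_n\|_\infty\lesssim\mu_n$.
2. Replace it by $q_n(Y_{t+h},Z_t)$. The event $\mathcal E_t$ costs $O(4^ne^{-c'n^2})$. Off $\mathcal E_t$, either both expressions vanish, or $Z_t$ and $Z_{t+h}$ lie in $A_n$ within distance $\eta r$. By (4.6), the error there is at most $C\omega_nm_n^2\eta^\beta\mathbf 1_{A_n}(Z_t)$.
3. Condition on $\mathcal F_t$, and replace the result by $P_h[q_n(\Phi(\cdot),z)](X_t)$ evaluated at $z=Z_t$. By Lemma 2.1(c), the error is at most $C\omega_nm_n^2h^{\beta/2}\mathbf 1_{A_n}(Z_t)$.

By (4.1), $m_n^2(\eta^\beta+h^{\beta/2})=o(s_n^2)$. Also $\mathbf 1_{A_n}\le\sum_{|j-n|\le2}\chi_j$. Since $X_t\in U$ for $t<\tau$, (4.7) yields
$$\mathbb E\int_0^\tau q_n(Y_t,Z_t)\,dt\ge\omega_ns_n^2\Big(cI_n-\varepsilon_n\sum_{|j-n|\le2}I_j\Big)-e_n.$$
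Here $\varepsilon_n\to0$ and $\sum e_n<\infty$, and neither sequence depends on $M$.

Sum over $n_1\le n\le3M$. Neighboring values of $\omega_ns_n^2$ are comparable. So for large $n_1$, the errors with $n_1\le j\le3M$ are absorbed by half of the main term. The errors with $j<n_1$ are bounded. So are those with $j>3M$, because there $\omega_js_j^2\lesssim8^{M-j}4^j\le1$.

Insert the result in (4.4), and use $\omega_n=1$ for $n\le M$. Adding the bounded terms $s_n^2I_n$ for $1\le n<n_1$ gives (4.3). $\square$

**Corollary 4.2.** *Suppose $b$ is stretching in $U$ at the scales $n_0\le n\le6M$. Let $i\ge1$ and $1\le k\le j\le M$ be integers, and let $0<t\le T$. Every pair with $|X_0-X_0'|\ge2^{-i}$ satisfies*
$$\mathbb P\big(|X_t-X'_t|<2^{-j},\ t<\tau_U\big)\le C\Big(\frac iM+\frac kj+\frac1t\sum_{n>k/2}s_n^{-2}\Big).\tag{4.9}$$

*Proof.* We may assume $j\ge2$. We have $\ell_0\le i+1$, and the event implies $\ell_t\ge j-1$. For $s\in[0,t]$, split the event according to the value of $\ell_s$.

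By (4.3), $\mathbb P(\ell_s\ge M,\ s<\tau_U)\le(i+C)/M$.

Next restart the pair at time $s$, conditioned on $\{\ell_s<k,\ s<\tau_U\}$. Then (4.3) gives
$$\mathbb P(\ell_s<k,\ \ell_t\ge j-1,\ t<\tau_U)\le\frac{k+C}{j-1}.$$

Finally, for an integer $1\le k'<M$, apply (4.3) with $2k'$ in place of $M$:
$$\mathbb E\int_0^{t\wedge\tau_U}\mathbf 1_{\{k'\le\ell_s\le2k'\}}\,ds\le\sum_{n=k'}^{2k'}I_n\lesssim\frac{k'}{s_{k'}^2}\lesssim\sum_{k'/2<n\le k'}s_n^{-2}.$$
Summing over $k'=k,2k,4k,\dots$ below $M$ bounds $\int_0^t\mathbb P(k\le\ell_s<M,\ s<\tau_U)\,ds$. Averaging the three bounds over $s\in[0,t]$ proves (4.9). $\square$

The next lemma applies to every drift of Section 2.

**Lemma 4.3.** *Fix $x\in U$ and $t>0$. Suppose that for every $N$ there is a tuple $(X^1,\dots,X^N,W)$ such that each $(X^i,W)$ has law $\mathbb X_x$ and*
$$\mathbb P\big(X^i_t=X^{i'}_t,\ X^i([0,t])\subset U\big)=0\qquad(i\ne i').$$
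*Then conditionally independent copies satisfy $\mathbb P(X_t=X'_t,\ t<\tau_U)=0$.*

*Proof.* Let $\Xi$ be a Borel function of the Brownian path. The $N$ events $\{X^i_t=\Xi(W),\ X^i([0,t])\subset U\}$ have equal probability and are disjoint up to null sets. Since $N$ is arbitrary, $\mathbb P(X_t=\Xi(W),\ t<\tau_U)=0$.

A conditionally independent copy can be realized as a Borel function of $W$ and of a uniform variable independent of $(X,W)$. Apply Fubini's theorem. $\square$

**Proposition 4.4.** *If $b$ is stretching in $U$ at all scales $n\ge n_0$, then (1.1) splits in $U$ at every $x\in U$.*

*Proof.* Let $M\to\infty$ in (4.9), and take $k=\lceil\sqrt j\rceil$. For every pair started from distinct points,
$$\mathbb P\big(|X_t-X'_t|<2^{-j},\ X([0,t])\subset U\big)\le\epsilon_j(t),\tag{4.10}$$
where $\epsilon_j(t)\to0$ as $j\to\infty$. The bound does not depend on the starting points.

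The system of $N$ copies of (2.3), driven by one $W$, has bounded continuous coefficients. By Skorokhod's existence theorem, it has a weak solution from any $N$ distinct points. Let these points tend to $x$, and pass to a subsequential weak limit. Each marginal $(X^i,W)$ of the limit has law $\mathbb X_x$. The event in (4.10) is open, so the bound passes to the limit. Thus Lemma 4.3 applies. Almost surely, conditionally independent copies differ at every rational $s\in(0,\tau_U)$.

Restart these copies at a rational time $s$, conditioned on $\{\ell_s\le i,\ s<\tau_U\}$. Apply (4.3), stopping also at the first zero of $Z$. The probability that they meet before $(s+T)\wedge\tau_U$ is at most $(i+C)/M$ for every $M$, so it is zero. Since $s$, $i$ and $T$ are arbitrary, the claim follows. $\square$

## 5. Lacunary drifts

### Construction and proof of Theorem A(2)

For each coordinate plane $\operatorname{span}(e_i,e_{i'})$, take the four vectors $e_i$, $e_{i'}$, $e_i+e_{i'}$, $e_i-e_{i'}$. Multiply them by a positive odd integer, using different integers for different planes. Call the resulting finite family $(\xi_j)$. Let $v_j$ be a unit vector perpendicular to $\xi_j$ in the corresponding plane. The frequencies $\pm2^k\xi_j$ are all distinct.

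For $N\le\infty$, define
$$b^N(x)=\sum_{k=1}^Na_k\sum_jv_j\sin(2^k\xi_j\cdot x).$$
These fields are periodic, divergence-free and uniformly bounded in $\mathcal B^a$.

**Lemma 5.1.** *Suppose $\sum1/(ka_k^2)<\infty$. There are data, independent of $N$ and with $s_n^2=na_n^2$, for which $b^N$ is stretching in $\mathbb R^d$ at all scales $n_0\le n\le N$.*

*Proof.* Take
$$\beta=\tfrac34,\qquad V=\log_2|z|,\qquad m_n=C_1na_n,\qquad k_n=\lceil(\log n)^2\rceil,\qquad h_n=2^{-k_n}.$$
Then (4.1) holds, because $m_n$ grows polynomially and $h_n$ decays faster than any power of $n$. We have
$$G(x)=\sum_{k=1}^Na_k2^{-k}\sum_j\frac{2\big(1-e^{-4^k|\xi_j|^2/2}\big)}{|\xi_j|^2}\,v_j\otimes\xi_j\,\cos(2^k\xi_j\cdot x).$$
For $|z|\le r_n$, the doubling property gives
$$\|\delta_zG\|_\infty\lesssim na_n|z|+|z|^\beta\sum_{k>n}a_k2^{-k(1-\beta)}\lesssim na_nr_n^{1-\beta}|z|^\beta.$$
This is (S1) for large $C_1$.

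For (S2), let $z\in A_n$. Let $G'$ be the part of $G$ with $k\ge k_n$, with the exponentials deleted. The Lipschitz constant of $G-G'$ is $O(1+k_na_{k_n})=o(s_n)$.

The function $G'$ has period $2\pi2^{-k_n}$, and $4^{k_n}h_n=2^{k_n}$. So $P_{h_n}[\delta_zG'(\delta_zG')^T]$ differs from its spatial mean by $O(m_n^2r_n^2e^{-2^{k_n}/2})=o(r_n^2)$. By orthogonality, that mean is
$$4\sum_{k=k_n}^Na_k^24^{-k}\sum_j\frac{1-\cos(2^k\xi_j\cdot z)}{|\xi_j|^2}\,v_j\otimes v_j.$$

Expand the cosine to second order for $k\le n$, and bound it trivially for $k>n$. The total error is $O(a_n^2r_n^2)$. Restoring $G-G'$ by Cauchy–Schwarz, we obtain
$$Q_n(x,z)=2\Big(\sum_{k=k_n}^na_k^2\Big)\sum_j\frac{(\xi_j\cdot z)^2}{|\xi_j|^2}\,v_j\otimes v_j+o(s_n^2r_n^2),$$
uniformly in $x$, $z$ and $N\ge n$. Since $\sum_{k=k_n}^na_k^2\asymp s_n^2$, the trace bound follows.

Put $e=z/|z|$, so that $\nabla^2\log|z|=(I-2e\otimes e)/|z|^2$. It remains to bound from below
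$$\sum_j\frac{(\xi_j\cdot e)^2}{|\xi_j|^2}\big(1-2(v_j\cdot e)^2\big).$$
Fix a coordinate plane, and let $p$ be the squared length of the projection of $e$ onto it. The four directions in this plane are spaced by $\pi/4$. For some angle $\vartheta$, they contribute
$$\sum_{l=0}^3p\cos^2\!\big(\vartheta+\tfrac{l\pi}4\big)\Big(1-2p\sin^2\!\big(\vartheta+\tfrac{l\pi}4\big)\Big)=2p-p^2\ge p.$$
The sum of $p$ over all coordinate planes is $d-1\ge1$. This proves (S2). $\square$

Theorem A(2) follows from Proposition 4.4 with $b=b^\infty$. Multiplying all the $b^N$ by a positive constant changes only the constants in the data.

### Proof of Theorem C

Choose $\nu>q/(2-q)$ and $a_k=(1+k)^\nu$. For integers $p\ge1$, put
$$j_p=p^22^p,\qquad M_p=p^42^p,\qquad t_p=\sum_{l\ge p}l^24^{-\nu l}.$$
Set $b(t)=b^{6M_p}$ on $[t_{p+1},t_p)$, and $b(t)=0$ for $t\ge t_1$. Then $b\in L^\infty\mathcal B^a$. Since $q(\nu+1)<2\nu$,
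$$\int_0^\infty\|b(t)\|_\infty^q\,dt\lesssim\sum_pp^24^{-\nu p}M_p^{q(\nu+1)}<\infty.$$

On $[\varepsilon,\infty)$, the drift has bounded spatial derivatives of all orders, and hence so does $u$. Apply Itô's formula there and let $\varepsilon\to0$. This shows that every ordinary weak solution satisfies (2.3), and so has law $\mathbb X_x$.

Fix $x$ and $N$. For large $P$ and $1\le i\le N$, let $X^{i,P}$ solve the equation with drift $b\mathbf 1_{\{t\ge t_P\}}$ from $x+i2^{-j_P}e_1$, all with the same $W$. At time $t_P$, these solutions are at least $2^{-j_P}$ apart.

Apply Corollary 4.2 on $[t_{p+1},t_p]$ with parameters $(i,k,j,M)=(j_{p+1},2^p,j_p,M_p)$. Each term in (4.9) is $O(p^{-2})$. So a separation of at least $2^{-j_{p+1}}$ at time $t_{p+1}$ becomes a separation of at least $2^{-j_p}$ at time $t_p$, except with conditional probability $O(p^{-2})$. Summing gives
$$\mathbb P\big(|X^{i,P}_{t_p}-X^{i',P}_{t_p}|<2^{-j_p}\big)\le C/p\qquad(i\ne i',\ p<P).\tag{5.1}$$

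Since $b\in L^1_tC_b$, the paths $X^{i,P}-W$ are equicontinuous. Take a subsequential weak limit as $P\to\infty$. By dominated convergence, each $X^i$ solves the integral equation from $x$. The process $W$ remains a Brownian motion in the joint filtration. Thus each $(X^i,W)$ is an ordinary weak solution.

The bound (5.1) passes to the limit. After time $t_p$ the drift is Lipschitz in space, so two solutions that differ at $t_p$ never meet afterwards. Letting $p\to\infty$ shows that the $X^i_t$ are almost surely distinct for every $t>0$.

By Lemma 4.3, conditionally independent copies differ at every $t_p$ almost surely. By the same Lipschitz property, they differ at all positive times. $\square$

## 6. Random fields: proof of Theorem B

In this section, expectations and the norms $\|\cdot\|_p$ refer to the random field.

### The averaged covariance and the function $V$

The covariance of $\operatorname{div}K_0$ is continuous and compactly supported, so its spectral measure has a density. Let $S(\xi)$ be the real part of this density. It is symmetric and nonnegative, and the assumptions give
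$$S(\xi)\xi=0,\qquad\int(1+|\xi|^{-2})\operatorname{tr}S\,d\xi<\infty,\qquad\int e\cdot Se\,d\xi>0\quad(e\ne0).$$
Define
$$\mathcal D_0(z)=8\int\frac{1-\cos(\xi\cdot z)}{|\xi|^2}S(\xi)\,d\xi,\qquad\mathcal D(z)=\sum_{k\in\mathbb Z}L^{-2\gamma k}\mathcal D_0(L^kz).$$
We have $|\mathcal D_0(z)|\lesssim\min(1,|z|^2)$ and $|\nabla\mathcal D_0(z)|\lesssim\min(1,|z|)$.

Fix $\beta\in(\gamma/2,\gamma)\setminus\{1/2\}$. Then $\mathcal D$ is locally $\beta$-Hölder on $\mathbb R^d$ and positive definite away from $0$. It satisfies $\mathcal D(Lz)=L^{2\gamma}\mathcal D(z)$, and $\operatorname{div}\mathcal D=0$ in distributions.

**Lemma 6.1.** *There are a function $V$ as in Section 4 and a constant $\Lambda>0$ such that $\mathcal D:\nabla^2V=\Lambda|z|^{2\gamma-2}$.*

*Proof.* The operator $\mathcal A=|z|^{2-2\gamma}\mathcal D:\nabla^2$ commutes with dilation by $L$. It descends to the compact connected manifold $(\mathbb R^d\setminus\{0\})/L^{\mathbb Z}$. There it is uniformly elliptic, with $C^\beta$ coefficients and no zeroth-order term.

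By Schauder theory, $\mathcal A:C^{2,\beta}\to C^\beta$ is Fredholm of index zero. By the maximum principle, its kernel consists of the constants, and $1$ is not in its range. So the range and the constants together span $C^\beta$. The function $\mathcal A\log_2|z|$ is invariant under dilation by $L$. Hence there are $\phi\in C^{2,\beta}$ and $\Lambda\in\mathbb R$ with $\mathcal A(\log_2|z|+\phi)=\Lambda$.

Set $V=\log_2|z|+\phi$. Because $\operatorname{div}\mathcal D=0$, we have $\operatorname{div}(\mathcal D\nabla V)=\Lambda|z|^{2\gamma-2}$ away from $0$. Test this against $\psi(V)$, with $\psi$ as in Section 4. Cutting off at radius $\varepsilon$ around the origin costs $O(\varepsilon^{d+2\gamma-2})$, which tends to $0$. Therefore
$$\Lambda\int|z|^{2\gamma-2}\psi(V)\,dz=-\int\psi'(V)\,\nabla V\cdot\mathcal D\nabla V\,dz>0.\qquad\square$$

### Verification of (S1)

Fix $R$, and write $\zeta=\zeta_R$. For $0\le t_1<t_2\le1$, define
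$$\mathcal T_{t_1,t_2}F=\int_{t_1}^{t_2}\nabla P_t\operatorname{div}F\,dt,\qquad\mathcal T=\mathcal T_{0,1}.$$
Then $G=\mathcal T(\zeta K)$.

Suppose $F$ has finite Hölder seminorm $[F]_\alpha$, with $0<\alpha<1$. Then $|\nabla^iP_tF|\lesssim t^{(\alpha-i)/2}[F]_\alpha$ for $i\ge1$. Integrating the cases $i=2,3$ gives
$$|\delta_z\mathcal T_{t_1,t_2}F|\lesssim[F]_\alpha\min\big(|z|^\alpha,\ |z|\,t_1^{(\alpha-1)/2}\big).\tag{6.1}$$
By Minkowski's inequality, this also holds for $L^p(\Omega)$-valued $F$.

For every $p<\infty$,
$$\|\delta_zK^\circ(x)\|_p\lesssim\sum_{k\ge0}L^{-\gamma k}\min(1,L^k|z|)\lesssim|z|^\gamma.$$
By Kolmogorov's criterion and (6.1), almost surely $\zeta K$, $G$ and $\mathcal T(\zeta K^\circ)$ belong to $C^{\gamma'}$ for every $\gamma'<\gamma$. So $b\in C^{\beta-1}$. It is divergence-free because $\zeta K$ is antisymmetric, and Section 2 gives weak well-posedness.

Choose
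$$s_n=r_n^{\gamma-1},\qquad h_n=r_n^{2-\gamma},\qquad m_n=s_n+r_n^{\beta-1}\sup_{0<|z|\le r_n}|z|^{-\beta}\|\delta_zG\|_\infty.$$
Then (S1) holds by definition. Almost surely, $m_n=r_n^{\gamma-1-o(1)}$ and $\mu_n=r_n^{\gamma-o(1)}$. Since $\theta>\gamma$, (4.1) holds.

### Verification of (S2)

By Lemma 6.1, it suffices to show that almost surely
$$\sup_{x\in B_R,\ z\in A_n}|Q_n(x,z)-\mathcal D(z)|=o(r_n^{2\gamma}).\tag{6.2}$$
Write $r=r_n$ and $h=h_n$, and fix $z\in A_n$. Put $\Gamma=\delta_z\mathcal TK^\circ$. This field is stationary, and $\|\Gamma(y)\|_p\lesssim r^\gamma$ by (6.1).

**The mean.** The map $b\mapsto G$ has Fourier multiplier $2i\xi|\xi|^{-2}(1-e^{-|\xi|^2/2})$. Without the exponential, independence of the $K_k$ would give $\Gamma$ the covariance $\sum_{k\ge0}L^{-2\gamma k}\mathcal D_0(L^kz)$. The exponential changes this by $O(r^2)$, because $K^\circ$ has finite variance. The terms of $\mathcal D$ with $k<0$ are also $O(r^2)$. Thus
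$$\mathbb E[\Gamma\Gamma^T]=\mathcal D(z)+O(r^2).\tag{6.3}$$

**Approximation by a field of finite range.** Put $\varrho_1=r^{1-\gamma/6}$ and $\varrho_2=r^{1-\gamma/3}$, so that $r\ll\varrho_1\ll\varrho_2\ll\sqrt h$. Put $\alpha=(1+\gamma)/2$. We modify $\Gamma$ in three steps, measuring errors in $L^p(\Omega)$.

1. Replace $\mathcal T$ by $\mathcal T_{0,\varrho_1^2}$. By (6.1), the error is $O(r\varrho_1^{\gamma-1})$.
2. Delete the terms of $K^\circ$ with $L^{-k}>\varrho_1$. Their sum has $L^p$-valued $\alpha$-Hölder seminorm $O(\varrho_1^{\gamma-\alpha})$, so the error is $O(r^\alpha\varrho_1^{\gamma-\alpha})$.
3. Delete the part of the kernel of $\mathcal T_{0,\varrho_1^2}$ outside $B_{\varrho_2}$. By Gaussian decay, its $L^1$ norm is smaller than any power of $r$.

The resulting field $\tilde\Gamma$ is stationary, with range of dependence $O(\varrho_2)$. With $c_*=\gamma(1-\gamma)/12$, it satisfies
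$$\|\Gamma(y)-\tilde\Gamma(y)\|_p\lesssim_p r^{\gamma+c_*}.\tag{6.4}$$

**Concentration.** Partition space into cubes of side $C\varrho_2$. Split them into $2^d$ families, such that the restrictions of $\tilde\Gamma$ to the cubes of one family are independent. Each cube has $N(x,hI)$-mass $O((\varrho_2/\sqrt h)^d)$. For $p\ge2$, the Marcinkiewicz–Zygmund inequality gives
$$\big\|P_h[\tilde\Gamma\tilde\Gamma^T](x)-\mathbb E[\tilde\Gamma\tilde\Gamma^T]\big\|_p\lesssim_p(\varrho_2/\sqrt h)^{d/2}r^{2\gamma}=r^{2\gamma+\gamma d/12}.$$
Together with (6.3) and (6.4), this yields
$$\big\|P_h[\Gamma\Gamma^T](x)-\mathcal D(z)\big\|_p\lesssim_p r^{2\gamma+c_*}.\tag{6.5}$$

**The cutoff.** The field $(1-\zeta)K^\circ$ vanishes on $B_{R+3}$. So $\mathcal T((1-\zeta)K^\circ)$, as an $L^p$-valued function, is Lipschitz on $B_{R+2}$. It is $\gamma$-Hölder everywhere by (6.1). For $x\in B_R$, the $N(x,hI)$-mass outside $B_{R+1}$ is smaller than any power of $r$. Hence (6.5) remains true for $x\in B_R$ when $\Gamma$ is replaced by $\Gamma'=\delta_z\mathcal T(\zeta K^\circ)$.

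**Uniformity.** Take an $r^{3/\beta}$-net of $B_R\times A_n$ whose cardinality is at most a fixed power of $1/r$. Apply Markov's inequality with large $p$, and then the Borel–Cantelli lemma. Almost surely, for all large $n$,
$$|P_h[\Gamma'\Gamma'^T](x)-\mathcal D(z)|\le r^{2\gamma+c_*/2}$$
at every point of the net. The left side is $\beta$-Hölder in $(x,z)$, with an almost surely finite constant independent of $n$. So it is $o(r^{2\gamma})$ uniformly on $B_R\times A_n$.

Finally, (6.1) gives $\delta_zG-\Gamma'=\delta_z\mathcal T(\zeta K_*)=O(r^\alpha)=o(r^\gamma)$ uniformly. Cauchy–Schwarz now gives (6.2).

Almost surely, $b$ is therefore stretching in $B_R$ at all large scales, with data depending on the realization. Apply Proposition 4.4, and intersect the resulting events over the integers $R$. $\square$
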